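\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[The exact range for Lipschitz regularity in the plane]{The exact range of $(p,q)$-growth and $x$-dependence\\ for Lipschitz regularity in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study local minimizers $u:\Omega\subset\R^2\to\R^N$ of integrals
\[
\int_\Omega F(x,Du)\,dx
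\]
with $(p,q)$-growth and no radial structure, where $|F_{\xi x}|\le h(x)(1+|\xi|)^{s-1}$ and $h\in L^r$, $r>2$. We prove that they are locally Lipschitz, with H\"older continuous gradient, if
\[
\frac qp\le 3\qquad\text{and}\qquad \frac sp\le 1+\frac12-\frac1r ,
\]
both limit cases being included. For $N\ge4$ and every $p>1$, both conditions are also necessary. In particular, for every $q>3p$ we construct a smooth autonomous integrand having a minimizer with unbounded gradient, so that Morrey's two-dimensional theorem fails. In contrast, no bound on $q$ is needed for the existence of second derivatives, nor for Lipschitz continuity when $N=1$.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Morrey \cite{Morrey}, minimizers of smooth uniformly elliptic integrals in two independent variables are smooth, whatever the number of their components. In higher dimensions this is false \cite{SY,MS}. We determine to what extent Morrey's theorem extends to integrals
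\begin{equation}\label{functional}
\int_\Omega F(x,Du)\,dx,\qquad u:\Omega\subset\R^2\to\R^N,
\end{equation}
that satisfy the $(p,q)$-growth conditions of Marcellini \cite{M89,M91}.

Two restrictions on the exponents occur in this theory. The first is caused by the dependence on $x$, see \cite{ELM}. For integrands depending on $|Du|$, with coefficients in $W^{1,r}$ on a domain of $\R^n$, Eleuteri, Marcellini and Mascolo \cite{EMM} proved Lipschitz continuity when
\begin{equation}\label{oldgap}
\frac qp<1+\frac1n-\frac1r .
\end{equation}
Together with Passarelli di Napoli they recently reached equality in \eqref{oldgap}, for scalar minimizers and coefficients with derivatives in $L^r\log^\alpha L$, $\alpha>0$; see \cite{EMMP} and the sequel \cite{EP}.

The second restriction is already present for autonomous integrands. Marcellini's bound $q/p<1+2/n$ for scalar minimizers was improved to $q/p<1+2/(n-1)$, $n\ge3$, by Bella and Sch\"affner \cite{BS}; see \cite{S21} for higher integrability in the vectorial case. In the plane, Sch\"affner \cite{S24} proved Lipschitz continuity for $N=1$ and $q<3p$. For general planar systems the largest range known to us is $q<2p$, due to Bildhauer and Fuchs \cite{BF}. De Filippis, Koch and Kristensen \cite{DKK} removed this restriction for integrands whose Hessian is controlled by a sublinear power of $|F_\xi|$. The classical counterexamples \cite{M91} need higher dimensions, and leave open whether any bound on $q/p$ is necessary in the plane. We show that for systems it is, and that the exact bound is $q/p\le3$.

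To keep the two restrictions apart, we give the $x$-dependence its own exponent. Write $\jp\xi=(1+|\xi|^2)^{1/2}$. Let $\Omega\subset\R^2$ be open. We assume that $F$ and $F_\xi$ are continuous on $\Omega\times\R^{N\times2}$, that $F(x,\cdot)$ is of class $C^2$, that $F_\xi(\cdot,\xi)\in W^{1,1}_\loc$, and that $F(x,0)$ does not depend on $x$. Moreover
\begin{gather}
\lambda\jp\xi^{p-2}|\zeta|^2\le F_{\xi\xi}(x,\xi)\zeta\cdot\zeta\le\Lambda\jp\xi^{q-2}|\zeta|^2,\label{H1}\\
|F_{\xi x}(x,\xi)|\le h(x)\jp\xi^{s-1},\qquad h\in L^r_\loc(\Omega),\label{H2}
\end{gather}
for all $\xi,\zeta$ and all $x$ (almost all $x$ in \eqref{H2}). Here $\lambda,\Lambda>0$, $1<p\le q<\infty$, $s\ge p$ and $2<r<\infty$. The assumption in \cite{EMM,EMMP} corresponds to $s=q$.

\begin{definition}
A map $u\in W^{1,1}_\loc(\Omega;\R^N)$ with $F(x,Du)\in L^1_\loc(\Omega)$ is a local minimizer of \eqref{functional} if
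\[
\int_U F(x,Du)\,dx\le\int_U F(x,Du+D\varphi)\,dx
\]
for every open set $U\Subset\Omega$ and every $\varphi\in W^{1,1}_0(U;\R^N)$.
\end{definition}

Our results are the following three theorems. The first one covers both limit cases at once.

\begin{theorem}\label{T1}
Let $N\ge1$ and let $u$ be a local minimizer of \eqref{functional} under \eqref{H1}, \eqref{H2}. Assume that $q\le3p$ and
\begin{equation}\label{gap}
\frac sp\le1+\frac12-\frac1r .
\end{equation}
Then $u\in W^{1,\infty}_\loc(\Omega;\R^N)$ and $Du$ is locally H\"older continuous.
\end{theorem}

Taking $s=q$, we see that for nondegenerate planar problems the limit case of \cite{EMMP} holds without the logarithm, without radial structure, and for systems. The second theorem shows that the number $3$ cannot be increased, even if $F$ itself has standard growth.

\begin{theorem}\label{T2}
Let $p>1$, $q>3p$ and $N\ge4$. There is an autonomous integrand $F\in C^\infty(\R^{N\times2})$, satisfying \eqref{H1} and $c\jp\xi^p\le F(\xi)\le C\jp\xi^p$, which has a local minimizer $u$ in a disc centered at the origin with
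\[
|Du(x)|\simeq\Big(\log\frac1{|x|}\Big)^{\frac2{q-p}} .
\]
\end{theorem}

The minimizer is explicit. For $N=4$, in complex notation and with a large constant $L$, it is
\begin{equation}\label{example}
u(z)=\Big(t^{\gamma}z,\ L\,t^{\gamma-1}\frac{z^2}{|z|}\Big),\qquad t=\log\frac1{|z|},\quad\gamma=\frac2{q-p}.
\end{equation}
The third theorem shows that gradient singularities of power type never occur, and that the threshold $3p$ is a purely vectorial phenomenon. We set $V(\xi)=\jp\xi^{(p-2)/2}\xi$.

\begin{theorem}\label{T3}
Let $u$ be a local minimizer of \eqref{functional} under \eqref{H1}, \eqref{H2} and \eqref{gap}, with $q$ arbitrarily large. Then $V(Du)\in W^{1,2}_\loc(\Omega)$, and hence $Du\in L^t_\loc(\Omega)$ for all $t<\infty$. If $N=1$, then $Du$ is locally H\"older continuous.
\end{theorem}

A second, simpler example shows that \eqref{gap} is sharp for each $p$. This completes the picture.

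\begin{corollary}\label{Cor}
Let $N\ge4$. All local minimizers of all integrals satisfying \eqref{H1}, \eqref{H2} are locally Lipschitz if and only if $q\le3p$ and \eqref{gap} holds. Condition \eqref{gap} is necessary already for $N\ge2$.
\end{corollary}

We do not know whether $q\le3p$ is necessary for $N=2,3$. The proofs consist of the following steps.
\begin{itemize}
\item For regular solutions, we compare $u$ with its mollifications on well chosen squares. This yields a fractional estimate, and then an $L^q$ bound for $Du$ on the boundaries of many squares, for every $q$. A differential inequality turns it into a bound for the second derivatives.
\item A Caccioppoli inequality on circles then controls the total variation of the logarithm of the circular means of $\jp{Du}^{p/2}$. Only here do we use $q\le3p$.
\item The estimates pass to all local minimizers by approximation.
\item For Theorem \ref{T2} we prescribe $F$ and $F_\xi$ on the gradient image of \eqref{example}, and extend them with the bounds \eqref{H1}.
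\end{itemize}
The selection of good boundaries is inspired by \cite{BS}, and the boundary form of the Caccioppoli inequality by Piccinini and Spagnolo \cite{PS}. Building a convex integrand from the gradient image of a given map is the method of \v Sver\'ak and Yan \cite{SY} and of Mooney and Savin \cite{MS}. The latter start from $z^2/|z|$, which minimizes a degenerate convex integral. The new feature of \eqref{example} is the coupling of its two components: the slow decay of the second produces the convexity that is needed to sustain the growth of the first.

\section{Preliminary results}

We denote by $Q_\rho$ concentric open squares of side $2\rho$, parallel to the axes, and by $B_\rho$ discs. Boundary integrals are taken with respect to arc length, and $\nu$ is the outer normal. We write $A\simeq B$ if $cB\le A\le CB$ with positive constants $c,C$. We fix a radial mollifier $\phi\ge0$, supported in $B_1$ and positive on $\overline{B_{1/2}}$, and put $w_\ve=w*\phi_\ve$.

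For $t>1$ one has the standard relations (see \cite{AF} and \cite[Chapter 8]{Giusti})
\begin{equation}\label{alg}
\begin{gathered}
\int_0^1(1-\tau)\jp{\zeta+\tau(\xi-\zeta)}^{t-2}d\tau\simeq(\jp\xi+\jp\zeta)^{t-2},\\
c\,|\jp\xi^{p/2}-\jp\zeta^{p/2}|^2\le|V(\xi)-V(\zeta)|^2\simeq(\jp\xi+\jp\zeta)^{p-2}|\xi-\zeta|^2 .
\end{gathered}
\end{equation}
The first lemma is \cite[Lemma 6.1]{Giusti}.

\begin{lemma}\label{iter}
Let $f\ge0$ be bounded on $[a,b]$, and let $A,\alpha>0$. If $f(\rho_1)\le\frac12f(\rho_2)+A(\rho_2-\rho_1)^{-\alpha}$ whenever $a\le\rho_1<\rho_2\le b$, then $f(a)\le C(\alpha)A(b-a)^{-\alpha}$.
\end{lemma}

\begin{lemma}\label{ode}
Let $E\ge0$ be nondecreasing and absolutely continuous on $[a,b]$, and let $0<\vartheta<1$. If $E\le A+A(E')^\vartheta$ on a set of measure at least $\ell>0$, then $E(a)\le C(A,\vartheta,\ell)$.
\end{lemma}

\begin{proof}
If $E(a)>2A$, then $E'E^{-1/\vartheta}\ge(2A)^{-1/\vartheta}$ on that set. Integration gives $\ell(2A)^{-1/\vartheta}\le\frac{\vartheta}{1-\vartheta}E(a)^{1-1/\vartheta}$.
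\end{proof}

\begin{lemma}\label{interp}
Let $w\in L^2(\R^2)$, $0<\beta<1$ and $[w]^2=\sup_{y\ne0}|y|^{-\beta}\|w(\cdot+y)-w\|_2^2$.
\begin{enumerate}
\item[(i)] If $0<\vartheta<1$ and $\frac1t=\frac12-\frac{\vartheta\beta}4$, then $\|w\|_t\le C\|w\|_2^{1-\vartheta}[w]^\vartheta$.
\item[(ii)] If $2\le t<\frac2{1-\beta}$, then $\int_\R\|w(\cdot,x_2)\|_{L^t(\R)}^2\,dx_2\le C(\|w\|_2^2+[w]^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\ve_k=2^{-k}\ve$, write
\[
w=w_\ve*\phi_\ve+\sum_{k\ge0}(w_{\ve_{k+1}}-w_{\ve_k})*(\phi_{\ve_{k+1}}+\phi_{\ve_k}),
\]
and note that $\|w_{\ve_{k+1}}-w_{\ve_k}\|_2\le C\ve_k^{\beta/2}[w]$. In (i), Young's convolution inequality gives $\|w\|_t\le C\ve^{-\vartheta\beta/2}\|w\|_2+C\ve^{(1-\vartheta)\beta/2}[w]$, and we optimize in $\ve$. In (ii) we take $\ve=1$. The $L^2_{x_2}L^t_{x_1}$ norm of the $k$-th term is at most $C\ve_k^{\beta/2-1/2+1/t}[w]$, which is summable.
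\end{proof}

The last lemma is a quantitative Jensen inequality. Put
\[
h^{(\ve)}(x)=\Big(\frac1{|B_\ve|}\int_{B_\ve(x)}h^r\Big)^{1/r}.
\]
By Fubini's theorem, the $L^r$ norm of $h^{(\ve)}$ on a set is at most that of $h$ on its $\ve$-neighborhood.

\begin{lemma}\label{jensen}
Assume \eqref{H1}, \eqref{H2}. If $u\in W^{1,1}_\loc(\Omega;\R^N)$, $f=F(\cdot,Du)$, $g=\jp{Du}$ and $B_\ve(x)\Subset\Omega$, then
\[
c\int\phi_\ve(x-y)|V(Du(y))-V(Du_\ve(x))|^2dy\le f_\ve(x)-F(x,Du_\ve(x))+C\ve\,h^{(\ve)}(x)\,g_\ve(x)^s,
\]
where $c,C>0$ depend only on $N,p,r,\lambda$.
\end{lemma}

\begin{proof}
Let $\zeta=Du_\ve(x)$ and $y\in B_\ve(x)$. Morrey's inequality gives
\begin{equation}\label{morrey}
|F(y,\zeta)-F(x,\zeta)|+\jp\zeta\,|F_\xi(y,\zeta)-F_\xi(x,\zeta)|\le C\ve\,h^{(\ve)}(x)\jp\zeta^s,
\end{equation}
where for the first term we integrated from $0$ to $\zeta$. By \eqref{H1}, \eqref{alg} and \eqref{morrey},
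\begin{align*}
f(y)\ge{}&F(x,\zeta)+F_\xi(x,\zeta)\cdot(Du(y)-\zeta)+c|V(Du(y))-V(\zeta)|^2\\
&-C\ve\,h^{(\ve)}(x)\jp\zeta^{s-1}(\jp\zeta+g(y)).
\end{align*}
Integrate against $\phi_\ve(x-y)$. The linear term vanishes, and $\jp\zeta\le g_\ve(x)$.
\end{proof}

\section{A Caccioppoli type inequality}\label{S3}

Conditions \eqref{H1} and \eqref{H2} persist when $q$ and $s$ are increased. In Sections \ref{S3}--\ref{S5} we may therefore assume $q\ge3p$ and equality in \eqref{gap}. Then
\begin{equation}\label{expo}
\frac sp=\frac12+\frac1{r'},\qquad 2s\le q,\qquad p<sr'\le q.
\end{equation}
In this section and the next, $Q_{5R}\Subset\Omega$ with $R\le1$, the map $F_\xi$ is of class $C^1$ in $(x,\xi)$, and
\begin{equation}\label{growth}
c_0\jp\xi^p\le F(x,\xi)\le C_0\jp\xi^q .
\end{equation}
We consider a map $u\in C^1\cap W^{2,2}_\loc(\Omega;\R^N)$ such that $\sigma=F_\xi(x,Du)$ satisfies $\operatorname{div}\sigma=0$, and we set
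\[
g=\jp{Du},\qquad W=g^{p/2},\qquad H=h^2g^{2s-p},\qquad \cA=\sum_{i=1}^2F_{\xi\xi}(x,Du)Du_{x_i}\cdot Du_{x_i}.
\]
By \eqref{H1},
\begin{equation}\label{Alower}
\cA\ge\lambda g^{p-2}|D^2u|^2\ge c\big(|D(V(Du))|^2+|DW|^2\big).
\end{equation}
Let $K\ge\int_{Q_{5R}}F(x,Du)\,dx+\|h\|_{L^r(Q_{5R})}$. Constants $C_*$ and $c$ depend only on $N,p,q,r,\lambda$. Constants $C$ may also depend on $\Lambda,c_0,C_0,R$ and $K$.

We first bound the stress, which the energy density need not control pointwise.

\begin{lemma}\label{stress}
We have $\int_{Q_{4R}}|\sigma|^{q'}dx\le C$.
\end{lemma}

\begin{proof}
Convexity and \eqref{growth} give $\sigma\cdot\zeta\le\sigma\cdot Du+C_0\jp\zeta^q$ for every $\zeta$. Hence $|\sigma|^{q'}\le C\sigma\cdot Du+C$. Let $E(\rho)=\int_{Q_\rho}|\sigma|^{q'}$ and $\bar x\in\partial Q_\rho$. Since $\operatorname{div}\sigma=0$,
\[
E(\rho)\le C+C\int_{\partial Q_\rho}\sigma\nu\cdot(u-u(\bar x))\le C+CE'(\rho)^{1/q'}\int_{\partial Q_\rho}|Du| .
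\]
The last integral is at most $C$ on a set of radii $\rho\in(4R,5R)$ of measure at least $R/2$. Lemma \ref{ode} applies.
\end{proof}

\begin{lemma}\label{cacc}
Let $U_\rho\subset Q_{5R}$ be a family of concentric squares or discs. For almost every $\rho$ and every $\zeta\in\R^{N\times2}$,
\begin{equation}\label{Cacc}
\int_{U_\rho}\cA\le C_*\int_{U_\rho}H+C\int_{\partial U_\rho}\big(g^{\frac{q-p}2}\cA^{\frac12}+H^{\frac12}\big)\,g^{\frac{p-2}2}|Du-\zeta| .
\end{equation}
\end{lemma}

\begin{proof}
The fields $\sigma_{x_i}=F_{\xi\xi}Du_{x_i}+F_{\xi x_i}$ belong to $L^2_\loc$ and are divergence free. Denoting by $\zeta_i$ the columns of $\zeta$, for almost every $\rho$ we thus have
\[
\sum_i\int_{U_\rho}\sigma_{x_i}\cdot Du_{x_i}=\sum_i\int_{\partial U_\rho}\sigma_{x_i}\nu\cdot(u_{x_i}-\zeta_i).
\]
By \eqref{H2}, \eqref{Alower} and Young's inequality, $\sum_i\sigma_{x_i}\cdot Du_{x_i}\ge\frac12\cA-C_*H$. Since $|F_{\xi\xi}X|^2\le\Lambda g^{q-2}F_{\xi\xi}X\cdot X$, we also have $|\sigma_{x_i}|\le Cg^{(q-2)/2}\cA^{1/2}+hg^{s-1}$. This proves \eqref{Cacc}.
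\end{proof}

\section{The a priori estimate}

\begin{theorem}\label{apriori}
There is $\kappa_0=\kappa_0(N,p,q,r,\lambda)>0$ with the following property. In the setting of Section \ref{S3}, suppose that
\begin{equation}\label{small}
\kappa:=\|h\|_{L^r(Q_{5R})}\|W\|_{L^2(Q_{5R})}^{1-2/r}\le\kappa_0 .
\end{equation}
Then $\int_{Q_{2R}}\cA\,dx\le C$. If moreover $q=3p$ or $N=1$, then $\|Du\|_{C^{0,\alpha}(Q_{R/2})}\le C$, where $\alpha>0$ depends on the same quantities as $C$.
\end{theorem}

\begin{proof}
\textbf{Step 1: an $L^q$ bound on the boundaries of squares.} We claim that
\begin{equation}\label{slices}
\int_{2R}^{3R}\|g\|_{L^q(\partial Q_\rho)}\,d\rho\le C.
\end{equation}
Set $\beta=1-1/q$ and, for $\rho\le4R$,
\[
\cN(\rho)=\sup_{0<|y|<R/2}|y|^{-\beta}\int_{Q_\rho}|W(x+y)-W(x)|^2dx .
\]
This is finite since $W\in W^{1,2}(Q_{5R})$. We use the translation invariant norm
\[
\|\psi\|_\sharp=\Big(\int_\R\|\psi(\cdot,x_2)\|_{L^q}^p\,dx_2\Big)^{1/p}+\Big(\int_\R\|\psi(x_1,\cdot)\|_{L^q}^p\,dx_1\Big)^{1/p},
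\]
which satisfies $\int_0^{5R}\|\psi\|_{L^q(\partial Q_\rho)}\,d\rho\le C\|\psi\|_\sharp$.

Fix $3R\le\rho_1<\rho_2\le4R$ and put $\delta=(\rho_2-\rho_1)/4$. Take $\chi\in C_c^\infty(Q_{\rho_2};[0,1])$ with $\chi=1$ on $Q_{\rho_1+3\delta}$ and $|D\chi|\le C/\delta$. Set $w=\chi W$ and $\tilde g=w^{2/p}$, so that $\tilde g=g$ on $Q_{\rho_1+3\delta}$. Then
\begin{equation}\label{Y}
Y:=\|w\|_2^2+[w]^2\le2\cN(\rho_2)+C\delta^{-2},\qquad\|\tilde g\|_\sharp\le CY^{1/p}.
\end{equation}
The second inequality is Lemma \ref{interp}(ii) with $t=2q/p<2q=2/(1-\beta)$.

Let $0<|y|<\delta/4$, $\ve=4|y|$ and $f=F(\cdot,Du)$. On $Q_{\rho_1+2\delta}$ we have
\[
\frac{|u-u_\ve|}\ve+|Du-Du_\ve|\le\Gamma:=\tilde g+\tilde g_\ve+\int_0^1\tilde g_{\tau\ve}\,d\tau,\qquad\|\Gamma\|_\sharp\le3\|\tilde g\|_\sharp .
\]
On a segment $J$ of length $\ve$ in this square it follows that $\sup_J|u-u_\ve|\le\int_J\Gamma\le\ve^\beta\|\Gamma\|_{L^q(J)}$. By \eqref{Y}, Lemma \ref{stress} and Fubini's theorem, we can therefore choose $\rho\in(\rho_1+\delta,\rho_1+2\delta)$ such that
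\begin{equation}\label{good}
\sup_{\partial Q_\rho}|u-u_\ve|\le\frac C\delta\ve^\beta Y^{1/p},\qquad\int_{\partial Q_\rho}|\sigma|\le\frac C\delta,\qquad\int_{Q_{\rho+\ve}\setminus Q_\rho}f\le\frac{C\ve}\delta .
\end{equation}
By \eqref{alg} and the triangle inequality, the left side in Lemma \ref{jensen} dominates $c$ times the mean of $|W(\cdot+y)-W|^2$ over $B_{\ve/4}(x)$. Integrating over $x\in Q_\rho$ we get
\begin{equation}\label{frac}
c\int_{Q_{\rho_1}}|W(\cdot+y)-W|^2\le\int_{Q_\rho}\big(f_\ve-F(x,Du_\ve)\big)+C_*\ve\|h\|_{L^r(Q_{5R})}\|\tilde g_\ve\|_{sr'}^s=:I+II .
\end{equation}
Convexity gives $f-F(x,Du_\ve)\le\sigma\cdot(Du-Du_\ve)$. Hence, by \eqref{good},
\[
I\le\int_{Q_{\rho+\ve}\setminus Q_\rho}f+\int_{\partial Q_\rho}\sigma\nu\cdot(u-u_\ve)\le C\delta^{-2}\ve^\beta(1+Y^{1/p}).
\]
To estimate $II$, let $\vartheta=p/s<1$, let $t$ be as in Lemma \ref{interp}(i), and put $\mu=pt/2$. By \eqref{expo}, $\frac s\mu-\frac1{r'}=\frac{1-\beta}2>0$. Young's convolution inequality and Lemma \ref{interp}(i) give
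\[
\|\tilde g_\ve\|_{sr'}^s\le C_*\ve^{\beta-1}\|\tilde g\|_\mu^s=C_*\ve^{\beta-1}\|w\|_t^{2s/p}\le C_*\ve^{\beta-1}\|w\|_2^{1-2/r}[w]^2 .
\]
Thus $II\le C_*\kappa\ve^\beta Y$. Translations with $|y|\ge\delta/4$ contribute at most $C/\delta$ to $\cN(\rho_1)$, so \eqref{frac} yields
\[
\cN(\rho_1)\le C_*\kappa Y+C\delta^{-2}(1+Y^{1/p}).
\]
If $\kappa_0$ is small, Young's inequality and \eqref{Y} imply $\cN(\rho_1)\le\frac12\cN(\rho_2)+C\delta^{-2p'}$. By Lemma \ref{iter}, $\cN(7R/2)\le C$. Now \eqref{Y}, with $\rho_1=3R$ and $\rho_2=7R/2$, proves \eqref{slices}.

\smallskip
\textbf{Step 2: second derivatives.} Let $E(\rho)=\int_{Q_\rho}\cA$ for $2R\le\rho\le3R$. We have $H=h^2W^{4/r'}$. With $t=4(r-1)/(r-2)$, the inequalities of H\"older and Gagliardo--Nirenberg give
\[
\int_{Q_\rho}H\le\|h\|_{L^r(Q_\rho)}^2\|W\|_{L^t(Q_\rho)}^{4/r'}\le C_*\kappa^2\int_{Q_\rho}\big(|DW|^2+\rho^{-2}W^2\big)\le C_*\kappa^2E(\rho)+C .
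\]
We use \eqref{Cacc} with $\zeta=0$. For $\kappa_0$ small the term $C_*\kappa^2E$ is reabsorbed, and
\[
E(\rho)\le C+CE'(\rho)^{1/2}\Big(\int_{\partial Q_\rho}g^q\Big)^{1/2}+C\int_{\partial Q_\rho}hg^s .
\]
Here $hg^s\le h^r+g^q$ by \eqref{expo}. By \eqref{slices}, $\int_{\partial Q_\rho}(h^r+g^q)\le C$ on a set of radii of measure at least $R/2$. Lemma \ref{ode} gives $E(2R)\le C$, which is the first assertion.

By Sobolev's and H\"older's inequalities it follows that, with $a=\frac12-\frac1r$,
\begin{equation}\label{allLt}
\|g\|_{L^t(Q_{2R})}\le C(t)\quad(t<\infty),\qquad\int_SH\le C|S|^a\quad\text{for measurable }S\subset Q_{2R}.
\end{equation}

\smallskip
\textbf{Step 3: the gradient bound for $q=3p$.} Fix $x_0\in Q_R$. For $0<\rho\le R$ and $B_\rho=B_\rho(x_0)$ we now set
\begin{gather*}
E(\rho)=\int_{B_\rho}\cA,\qquad d(\rho)=\rho E'(\rho),\\
m(\rho)=\frac1{2\pi\rho}\int_{\partial B_\rho}W\ge1,\qquad\omega(\rho)=\int_{B_\rho}H+\rho\int_{\partial B_\rho}H .
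\end{gather*}
By \eqref{Alower}, for almost every $\rho$,
\begin{equation}\label{circle}
\rho|m'|+\operatorname*{osc}_{\partial B_\rho}W+\operatorname*{osc}_{\partial B_\rho}V(Du)\le C\int_{\partial B_\rho}\cA^{1/2}\le Cd^{1/2}.
\end{equation}
Let $\zeta$ be the value of $Du$ at a minimum point of $g$ on $\partial B_\rho$. By \eqref{alg} and \eqref{circle}, $g^{(p-2)/2}|Du-\zeta|\le Cd^{1/2}$ on this circle. So \eqref{Cacc} gives, for any $q$,
\begin{equation}\label{hole}
E\le C\Big(\max_{\partial B_\rho}g^{\frac{q-p}2}\Big)d+C\omega .
\end{equation}
Moreover, by \eqref{allLt},
\begin{equation}\label{omega}
\int_{\rho/2}^\rho\omega(\tau)\frac{d\tau}\tau\le C\rho^{2a},\qquad\text{and hence}\qquad\int_0^R\omega(\tau)^{1/2}\frac{d\tau}\tau\le C.
\end{equation}
If $q=3p$, then $g^{(q-p)/2}=W^2\le C(m^2+d)$ on $\partial B_\rho$. Therefore $E^{1/2}\le C_1(md^{1/2}+d+\omega^{1/2})$, and where $E>0$ we obtain
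\[
2\frac{d^{1/2}}m\le C_1\frac d{E^{1/2}}+\frac{E^{1/2}}{C_1m^2}\le C_1\frac d{E^{1/2}}+\frac{d^{1/2}}m+d+\omega^{1/2}.
\]
On $\{E=0\}$ we have $d=0$ almost everywhere. We cancel $d^{1/2}/m$, divide by $\rho$ and integrate. In view of \eqref{circle}, \eqref{omega} and Step 2,
\[
\int_0^R\frac{|m'|}m\,d\rho\le C\big(E(R)^{1/2}+E(R)+1\big)\le C.
\]
Since $m(\rho)\le C$ for some $\rho\in(R/2,R)$, we conclude that $W(x_0)=m(0^+)\le C$.

\smallskip
\textbf{Step 4: the gradient bound for $N=1$.} By Step 2 there is $\rho\in(R,2R)$ with $k_0:=\max_{\partial Q_\rho}|Du|\le C$. Let $v=\pm u_{x_i}$, $k\ge k_0$ and $S_k=Q_\rho\cap\{v>k\}$. Testing $\operatorname{div}\sigma_{x_i}=0$ with $(v-k)_+$ in $Q_\rho$ gives
\[
\int_{S_k}g^{p-2}|Dv|^2\le C\int_{S_k}H\le C|S_k|^a .
\]
Also $\int_{S_k}g^{2-p}\le C|S_k|^{1-a/2}$ by \eqref{allLt}. For $l>k$, Sobolev's inequality then yields
\[
(l-k)|S_l|^{1/2}\le C\int_{S_k}|Dv|\le C|S_k|^{\frac12+\frac a4}.
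\]
De Giorgi's iteration shows that $v\le k_0+C$ in $Q_\rho$.

\smallskip
\textbf{Step 5: H\"older continuity.} In both cases $g\le C$ on $Q_R$. For discs $B_\rho\subset Q_R$, we divide \eqref{hole} by the radius and integrate over $(\rho/2,\rho)$. This gives
\[
E(\rho/2)\le C\big(E(\rho)-E(\rho/2)\big)+C\rho^{2a}.
\]
Filling the hole and iterating, we find $E(\rho)\le C\rho^{2\alpha}$ for centers in $Q_{R/2}$ and $\rho\le R/2$. Since now $|D^2u|^2\le C\cA$, Morrey's Dirichlet growth theorem ends the proof.
\end{proof}

\section{The approximation}\label{S5}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
Fix an open set $\Omega'\Subset\Omega$ and $x_0\in\Omega'$. As $F_\xi(\cdot,0)$ is bounded on $\Omega'$, we may add a constant to $F$ so that \eqref{growth} holds there. Since $r<\infty$, we can choose $Q_{7R}\Subset\Omega'$, centered at $x_0$ and with $R\le1$, such that
\begin{equation}\label{chooseR}
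\|h\|_{L^r(Q_{7R})}\Big(\frac1{c_0}\Big(1+\int_{\Omega'}F(x,Du)\,dx\Big)\Big)^{\frac12-\frac1r}\le\kappa_0 .
\end{equation}
Let $U=Q_{6R}$. By \eqref{expo}, $\ve\|\psi_\ve\|_{sr'}^s\le C\|\psi\|_p^s$ for $\psi\in L^p(\R^2)$. By the density of bounded functions, the left side tends to zero with $\ve$. We apply this to $\jp{Du}\mathbf 1_{Q_{7R}}$ and deduce from Lemma \ref{jensen} that
\begin{equation}\label{nogap}
\limsup_{\ve\to0}\int_UF(x,Du_\ve)\,dx\le\int_UF(x,Du)\,dx .
\end{equation}
Take $\ve_j\to0$, and then $\delta_j\in(0,1)$ with $\delta_j\int_U\jp{Du_{\ve_j}}^q\to0$. For $x\in U$ define
\[
F_j(x,\xi)=\big(F(\cdot,\xi)*\phi_{\tau_j}\big)(x)+\delta_j\jp\xi^q .
\]
By \eqref{morrey}, we can choose $\tau_j<R$ so small that $F\le F_j\le F+2\delta_j\jp\xi^q$. The integrands $F_j$ satisfy \eqref{H1} with the same $\lambda$, and \eqref{growth} with the same $c_0$, the upper constants being independent of $j$. They satisfy \eqref{H2} with $h_{\tau_j}$, and $(F_j)_\xi$ is of class $C^1$.

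Let $v_j$ minimize $\int_UF_j(x,Dv)\,dx$ in $u_{\ve_j}+W^{1,q}_0(U;\R^N)$. By minimality and \eqref{nogap},
\begin{equation}\label{energy}
\limsup_j\int_UF(x,Dv_j)\,dx\le\limsup_j\int_UF_j(x,Dv_j)\,dx\le\int_UF(x,Du)\,dx .
\end{equation}
A subsequence converges weakly in $W^{1,p}(U)$ to a map in $u+W^{1,p}_0(U)$. By lower semicontinuity, \eqref{energy}, the minimality of $u$ and strict convexity, this map is $u$.

For fixed $j$, the integrand $F_j$ is uniformly elliptic with standard $q$-growth. Since $2s\le q$, also $|(F_j)_{\xi x}|\le C_j\jp\xi^{(q-2)/2}$. The classical difference quotient argument therefore shows that $Z=\jp{Dv_j}^{(q-2)/2}Dv_j\in W^{1,2}_\loc(U)$, with
\[
\int_{B_\rho}|DZ|^2\le\frac{C_j}{\rho^2}\int_{B_{2\rho}\setminus B_\rho}|Z-\zeta|^2+C_j\rho^2
\]
for all $B_{2\rho}\Subset U$ and all constant $\zeta$. By Poincar\'e's inequality and hole filling, $Z$ is continuous. Thus $v_j\in C^1\cap W^{2,2}_\loc(U)$.

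By \eqref{chooseR} and \eqref{energy}, Theorem \ref{apriori} applies to $v_j$ for large $j$, with constants independent of $j$. Hence $V(Dv_j)$ is bounded in $W^{1,2}(Q_{2R})$, and a subsequence converges almost everywhere. Since $V$ is a homeomorphism, the limit is $V(Du)$, and so $V(Du)\in W^{1,2}(Q_{2R})$. If $q=3p$ or $N=1$, the bound for $Dv_j$ in $C^{0,\alpha}(Q_{R/2})$ also passes to $Du$.
\end{proof}

\section{The counterexamples}

The notation of Sections \ref{S3}--\ref{S5} is no longer in force. We put $P(\xi)=\jp\xi^p$ and begin with an extension lemma. Its first step is a weighted version of the convex envelope formula of Azagra, Le Gruyer and Mudarra \cite{ALM}.

\begin{lemma}\label{ext}
Let $1<p\le q$ with $q\ge2$, and let $\Sigma\subset\{y\in\R^k:|y|>1\}$ be a smooth embedded submanifold. Let $f:\Sigma\to\R$ and $\sigma:\Sigma\to\R^k$ be smooth. Suppose that for all $y,y'\in\Sigma$, with $M=|y|+|y'|$,
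\begin{gather}
f(y)\simeq|y|^p,\qquad|\sigma(y)|\le C|y|^{p-1},\label{E1}\\
f(y)-f(y')-\sigma(y')\cdot(y-y')\ge cM^{p-2}|y-y'|^2+cM^{2-q}|\sigma(y)-\sigma(y')|^2.\label{E2}
\end{gather}
If $\Sigma_0\subset\Sigma$ is closed in $\R^k$, then there is $F\in C^\infty(\R^k)$ which satisfies \eqref{H1}, $F\simeq P$, and $DF=\sigma$ on $\Sigma_0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a $C^{1,1}_\loc$ extension.} By \eqref{alg}, for small $\ve>0$ the pair $\tilde f=f-\ve P$, $\tilde\sigma=\sigma-\ve DP$ still satisfies \eqref{E1} and \eqref{E2}. With $\Psi(\xi)=\jp\xi^q$ and $y\in\Sigma$, set
\begin{align*}
\ell_y(\xi)&=\tilde f(y)+\tilde\sigma(y)\cdot(\xi-y),\\
\Psi_y(\xi)&=\Psi(\xi)-\Psi(y)-D\Psi(y)\cdot(\xi-y)\simeq(|\xi|+|y|)^{q-2}|\xi-y|^2 .
\end{align*}
We claim that, for a large constant $K$ and all $y,y'\in\Sigma$,
\begin{equation}\label{three}
\ell_{y'}\le\ell_y+K\Psi_y,\qquad\ell_{y'}\le KP,\qquad\ell_y+K\Psi_y\ge cP .
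\end{equation}
Indeed,
\[
\ell_{y'}(\xi)-\ell_y(\xi)=-\big(\tilde f(y)-\ell_{y'}(y)\big)+(\tilde\sigma(y')-\tilde\sigma(y))\cdot(\xi-y).
\]
If $|y'|\ge C_1(|\xi|+|y|)$ with $C_1$ large, this is at most $(-c+C/C_1)|y'|^p\le0$. Otherwise $M\le C(|\xi|+|y|)$, and by \eqref{E2} and Young's inequality it is at most $CM^{q-2}|\xi-y|^2\le C\Psi_y(\xi)$. This proves the first inequality. The second follows from the same alternative, with $y$ fixed, and from \eqref{E1}. For the third, $\ell_y(\xi)\ge c|y|^p$ if $|\xi-y|\le c_1|y|$ with $c_1$ small. In the remaining case $\Psi_y(\xi)\ge c(|\xi|+|y|)^p$, whereas $|\ell_y(\xi)|\le C(|\xi|+|y|)^p$.

Let $G$ be the convex envelope of
\[
U=\min\Big\{KP,\ \inf_{y\in\Sigma}(\ell_y+K\Psi_y)\Big\}.
\]
By \eqref{three}, $G\simeq U\simeq P$ and $\ell_y\le G\le\ell_y+K\Psi_y$. Moreover $U-C\Psi$ is concave for large $C$.

Since $U$ is continuous and superlinear, each $\xi$ is a convex combination $\sum_{i=0}^k\mu_i\xi_i$ with $G(\xi)=\sum\mu_iU(\xi_i)$. We may assume $\mu_0\ge1/(k+1)$, and then $\jp{\xi_0}\le C\jp\xi$. Replacing $\xi_0$ by $\xi_0\pm e/\mu_0$, we find
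\[
0\le G(\xi+e)+G(\xi-e)-2G(\xi)\le C\jp\xi^{q-2}|e|^2\qquad\text{for }|e|\le1 .
\]
Hence $F_0=G+\ve P$ is of class $C^{1,1}_\loc$ and satisfies \eqref{H1} almost everywhere. Also $F_0\simeq P$, and $F_0=f$, $DF_0=\sigma$ on $\Sigma$.

\smallskip
\textbf{Step 2: a smooth extension near $\Sigma$.} In a tubular neighborhood of $\Sigma$, with projection $\pi$, put
\[
F_1(\xi)=f(\pi\xi)+\sigma(\pi\xi)\cdot(\xi-\pi\xi)+K_1|\pi\xi|^{q-2}|\xi-\pi\xi|^2 .
\]
By Step 1, the differential of $f$ is the tangential part of $\sigma$. So $F_1=f$ and $DF_1=\sigma$ on $\Sigma$. If $X$ is tangent and $Y$ is normal at $y\in\Sigma$, then
\[
D^2F_1(y)(X+Y)\cdot(X+Y)=d\sigma(X)\cdot X+2\,d\sigma(X)\cdot Y+2K_1|y|^{q-2}|Y|^2 .
\]
Symmetrizing \eqref{E2} and letting $y'\to y$, we get
\[
d\sigma(X)\cdot X\ge c|y|^{p-2}|X|^2+c|y|^{2-q}|d\sigma(X)|^2 ,
\]
and in particular $|d\sigma(X)|\le C|y|^{q-2}|X|$. For large $K_1$, the function $F_1$ thus satisfies \eqref{H1} on $\Sigma$. By continuity it does so in a neighborhood of $\Sigma$. We fix constants $\lambda,\Lambda$ that serve for both $F_0$ and $F_1$.

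\smallskip
\textbf{Step 3: gluing.} We claim that every point of $\R^k$ is the center of a closed ball on which $F_0$ is a $C^1$ limit of smooth functions with two properties: they agree with $F_0$ to first order on $\Sigma_0$, and they satisfy \eqref{H1} with constants $\lambda/2,2\Lambda$. Away from $\Sigma_0$ it suffices to mollify.

In a small ball centered on $\Sigma_0$, let $d=\operatorname{dist}(\cdot,\Sigma)$. There
\[
|F_1-F_0|\le Cd^2,\qquad|D(F_1-F_0)|\le Cd .
\]
Take a smooth $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta>0$, the function $\chi=\chi_0(\eta\log(1/d))$ equals $1$ near $\Sigma$ and vanishes for $d\ge e^{-1/\eta}$. It satisfies $d|D\chi|+d^2|D^2\chi|\le C\eta$. Consider
\[
\chi F_1+(1-\chi)\,F_0*\phi_\delta .
\]
Its Hessian differs from $\chi D^2F_1+(1-\chi)(D^2F_0)*\phi_\delta$ by at most $C\eta+o(1)$ as $\delta\to0$. Taking first $\eta$ and then $\delta$ small proves the claim.

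Finally, take a locally finite smooth partition of unity $\{\omega_l\}$ subordinate to the interiors of these balls, and put $F=\sum\omega_lF^l$, where $F^l$ are the local approximations. Then $DF=\sigma$ on $\Sigma_0$, and
\[
\Big|D^2F-\sum\omega_lD^2F^l\Big|\le\sum\big(2|D\omega_l||D(F^l-F_0)|+|D^2\omega_l||F^l-F_0|\big).
\]
If each $F^l$ is close enough to $F_0$ in $C^1$, the right side is at most $\frac\lambda4\jp\xi^{p-2}$, and $|F-F_0|\le F_0/2$.
\end{proof}

We identify $\R^2$ with $\CC$ and use the real scalar product on $\CC^m$. For complex valued $w$, put
\[
\nabla w=(2w_z,2w_{\bar z}),\qquad\nabla^*w=(2w_z,-2w_{\bar z}).
\]
The correspondence $Dw\mapsto\nabla w$ is a linear similarity, so we may use $\nabla w$ as the gradient variable. Integration by parts shows that
\begin{equation}\label{null}
\int\nabla^*v\cdot\nabla\varphi\,dx=0\qquad\text{for }v\in W^{1,p'},\ \varphi\in W^{1,p}_0 .
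\end{equation}
Consequently, let $F$ satisfy \eqref{H1} and let $u$ have locally finite energy. If $F_\xi(x,\nabla u)=\nabla^*v$ with $v\in W^{1,p'}_\loc$, then $u$ is a local minimizer. This follows from convexity and \eqref{null}, because competitors of finite energy belong to $W^{1,p}$.

Write $z=e^{-t+i\theta}$. For $w=|z|a(t)e^{ik\theta}$ one computes
\begin{equation}\label{modes}
2w_z=\big((k+1)a-a'\big)e^{i(k-1)\theta},\qquad2w_{\bar z}=-\big((k-1)a+a'\big)e^{i(k+1)\theta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\gamma=2/(q-p)$ and $\beta=\gamma(p-1)$. The assumption $q>3p$ means exactly that
\begin{equation}\label{key}
\beta+\gamma=\gamma p<1 .
\end{equation}
We can therefore fix $L$ so large that
\begin{equation}\label{L}
12L(1-\gamma)>(12L+4\gamma)\beta .
\end{equation}
Set $A(t)=t^\gamma$, $a(t)=Lt^{\gamma-1}$ and $b(t)=t^\beta$. For $t>T$, with $T$ large, define
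\[
u=\Big(A(t)z,\ a(t)\frac{z^2}{|z|}\Big),\qquad v=\Big(b(t)z,\ b(t)\frac{z^2}{|z|}\Big).
\]
If $N>4$ we append zero components. By \eqref{modes}, after reordering the coordinates,
\[
y:=\nabla u=\big(X_j(t)e^{ij\theta}\big)_{j=0}^3,\qquad\sigma:=\nabla^*v=\big(S_j(t)e^{ij\theta}\big)_{j=0}^3,
\]
where
\[
\begin{array}{llll}
X_0=2A-A',\quad&X_1=3a-a',\quad&X_2=-A',\quad&X_3=-a-a',\\[1mm]
S_0=2b-b',&S_1=3b-b',&S_2=b',&S_3=b+b'.
\end{array}
\]
Since $X_0'>0$ and $X_1>0$, the map $(t,e^{i\theta})\mapsto y$ is an embedding. Let $\Sigma$ be its image, and regard $\sigma$ as a function on $\Sigma$. We have $|y|\simeq t^\gamma$ and $|\sigma|\le Ct^\beta$. Let $f=f(t)$ be a fixed primitive of
\[
\sum_jS_jX_j'=4\gamma t^{\gamma p-1}+O(t^{\gamma p-2}).
\]
Then $f\simeq t^{\gamma p}$ for $T$ large, so \eqref{E1} holds.

We now verify \eqref{E2}. Let $y,y'$ correspond to $(t,\theta)$ and $(\tau,\theta-\psi)$, with $|\psi|\le\pi$, and let $\bar t=\max\{t,\tau\}$. The constants below do not depend on $T$. The left side of \eqref{E2} equals $I+J$, where
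\[
I=\int_\tau^t\!\int_\tau^{t_1}\sum_jS_j'(t_2)X_j'(t_1)\,dt_2\,dt_1,\qquad J=\sum_{j=1}^3S_j(\tau)X_j(t)(1-\cos j\psi).
\]
Uniformly for $t_1,t_2>T$, the integrand of $I$ is $4\beta\gamma\,t_2^{\beta-1}t_1^{\gamma-1}(1+O(1/T))$. Since $\beta,\gamma<1$, for large $T$ and either order of $t,\tau$ we get
\begin{equation}\label{Ibound}
I\ge\beta\gamma\,\bar t^{\,\gamma p-2}(t-\tau)^2 .
\end{equation}
The products $S_2(\tau)X_2(t)$ and $S_3(\tau)X_3(t)$ are negative, and $1-\cos j\psi\le j^2(1-\cos\psi)$. Therefore
\[
J\ge(1-\cos\psi)\sum_jj^2S_j(\tau)X_j(t).
\]
In this sum the leading terms $\pm9a(t)b(\tau)$ cancel, and what remains is
\begin{align*}
\sum_jj^2S_j(\tau)X_j(t)&=-12a'(t)b(\tau)-\big(12a(t)+4A'(t)\big)b'(\tau)-8a'(t)b'(\tau)\\
&\ge t^{\gamma-1}\tau^\beta\Big(\frac{12L(1-\gamma)}t-\frac{(12L+4\gamma)\beta}\tau\Big).
\end{align*}
By \eqref{L} there is $\eta>0$ such that $J\ge c\,\bar t^{\,\gamma p-2}\psi^2$ whenever $|t-\tau|\le\eta\bar t$. If instead $|t-\tau|>\eta\bar t$, then
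\[
I\ge\beta\gamma\eta^2\,\bar t^{\,\gamma p},\qquad|J|\le Ct^{\gamma-1}\tau^\beta\le\frac CT\,\bar t^{\,\gamma p},
\]
so that $|J|\le I/2$ for large $T$. Together with \eqref{Ibound}, in both cases we obtain
\begin{equation}\label{separation}
I+J\ge c\,\bar t^{\,\gamma p-2}\Delta^2,\qquad\Delta^2=(t-\tau)^2+\psi^2 .
\end{equation}

To bound the right side of \eqref{E2}, we join the two points by an arc at level $\bar t$ and a radial segment. Since $|t^\alpha-\tau^\alpha|\le\bar t^{\,\alpha-1}|t-\tau|$ for $0<\alpha<1$, we find
\[
|y-y'|\le C\bar t^{\,\gamma-1}\Delta,\qquad|\sigma(y)-\sigma(y')|\le C\bar t^{\,\beta}\Delta,\qquad M\simeq\bar t^{\,\gamma}.
\]
Now $\gamma(2-q)+2\beta=\gamma p-\gamma(q-p)=\gamma p-2$. Hence
\[
M^{p-2}|y-y'|^2+M^{2-q}|\sigma(y)-\sigma(y')|^2\le C\bar t^{\,\gamma p-2}\Delta^2,
\]
and \eqref{E2} follows from \eqref{separation}.

We apply Lemma \ref{ext} in $\R^{2N}$ to the closed set $\Sigma_0\subset\Sigma$ given by $t\ge2T$. The resulting integrand satisfies $DF(\nabla u)=\nabla^*v$ for $0<|z|<e^{-2T}$. The maps $u$ and $v$ are continuous at the origin, and their gradients are integrable to every finite power. By \eqref{null}, $u$ is a local minimizer in the whole disc $\{|z|<e^{-2T}\}$. Finally, $|Du|\simeq t^\gamma$.
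\end{proof}

The last example is in the spirit of De Giorgi \cite{DG}, with the $x$-dependence acting only on large gradients.

\begin{proof}[Proof of Corollary \ref{Cor}]
By Theorems \ref{T1} and \ref{T2}, it remains to find a non-Lipschitz minimizer when $N\ge2$ and \eqref{gap} fails. In that case there is $\vartheta\in(0,2/p)$ such that
\begin{equation}\label{theta}
\vartheta(s-p)>1-\frac2r .
\end{equation}
In the unit disc, let $u=z|z|^{-\vartheta}\in W^{1,p}$ and $v=z|z|^{-\vartheta(p-1)}\in W^{1,p'}$, with zero components appended if $N>2$. By \eqref{modes}, $y=\nabla u$ satisfies
\[
|y|\simeq|z|^{-\vartheta},\qquad\nabla^*v\cdot y=(4-2\vartheta p)|z|^{-\vartheta p}.
\]
For small $\ve>0$, the field $\tau=\nabla^*v-\ve DP(y)$ therefore satisfies $|\tau|\le C|y|^{p-1}$ and $e:=\tau\cdot y\simeq|y|^p$. Define a Euclidean norm $n(z,\cdot)$ by
\[
n(z,\xi)^2=\frac{(\tau\cdot\xi)^2}{e^2}+\frac{|\xi|^2}{|y|^2}-\frac{(y\cdot\xi)^2}{|y|^4}.
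\]
Splitting $\xi$ into its components along and orthogonal to $y$, we see that $n\simeq|\xi|/|y|$. Moreover $n(z,y)=1$ and $n_\xi(z,y)=\tau/e$.

Let $\Phi$ be smooth and convex on $[0,\infty)$, with $\Phi=0$ on $[0,\frac12]$ and $\Phi'(t)=t^{p-1}$ for $t\ge1$. Put
\[
F(z,\xi)=\ve P(\xi)+e(z)\,\Phi(n(z,\xi)).
\]
The second term is convex in $\xi$ and vanishes unless $|\xi|\ge c|z|^{-\vartheta}$. In particular $F$ extends smoothly to $z=0$. The Hessian of that term is at most $Ce\,n^{p-2}|y|^{-2}\le C\jp\xi^{p-2}$ on its support. So \eqref{H1} holds with $q=p$, and hence with every $q\ge p$.

A derivative in $z$ multiplies the bounds for $y$, $\tau$ and $e$ by $C/|z|$. Thus
\[
|F_{\xi x}|\le\frac C{|z|}\,|\xi|^{p-1}\mathbf 1_{\{|\xi|\ge c|z|^{-\vartheta}\}}\le C|z|^{\vartheta(s-p)-1}\jp\xi^{s-1},
\]
and \eqref{H2} holds by \eqref{theta}. Finally $F_\xi(z,\nabla u)=\ve DP(y)+\tau=\nabla^*v$. By \eqref{null}, $u$ is a local minimizer, and its gradient is unbounded near the origin.
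\end{proof}

\end{document}
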